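\documentclass[10pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.5em,itemsep=2pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introproposition}[introtheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qb}{\breve{\mathbb Q}_p}
\newcommand{\Cp}{\mathbb C_p}
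\newcommand{\bbB}{\mathbb B}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbV}{\mathbb V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cHom}{\mathcal Hom}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\adm}{\mathrm a}
\newcommand{\wa}{\mathrm{wa}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\BdR}{B_{\dR}}
\newcommand{\tS}{\widetilde S}
\newcommand{\tB}{\widetilde B}
\newcommand{\tL}{\widetilde\Lambda}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
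\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\BC}{BC}

\title{Maximality of admissible $p$-adic period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(G,\{\mu\},[b])$ be a period datum over $\Qp$. Rapoport and Zink predicted that the crystalline Galois representations attached to the classical weakly admissible points are the fibers of a local system. Hartl conjectured that there is a largest open subspace carrying such a local system, namely the admissible locus. We prove this for every minuscule period datum. More generally, consider a family of filtrations on an isocrystal, parametrized by any smooth rigid space. We show that the associated Galois representations are the fibers of a local system if and only if the family satisfies Griffiths transversality and is admissible at every analytic point. We also show that, for adjoint groups with $\mu$ nontrivial on every simple factor, the universal local system is determined by its classical fibers up to unique isomorphism.
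\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive group over $\Qp$, let $\{\mu\}$ be a geometric conjugacy class of cocharacters with reflex field $E$, and let $b\in G(\Qb)$. The flag variety $\cF=\cF(G,\mu)$ over $\breve E$ contains the weakly admissible locus $\cF^\wa\subset\cF^\an$ of Rapoport and Zink \cite{RZ}. It is an open Berkovich subspace, which we assume to be nonempty. A representation $\rho$ of $G$ and a classical point $s\in\cF^\wa$ determine a weakly admissible filtered isocrystal, and hence, by Colmez--Fontaine \cite{CF}, a crystalline representation $V_{\rho,s}$ of the Galois group of the residue field of $s$.

Rapoport and Zink conjectured that the $V_{\rho,s}$ are the fibers of a $\Qp$-local system on a space which is \'etale over $\cF^\wa$ and has the same classical points \cite[p.~29]{RZ}. Hartl's refinement \cite[Conjecture~2.3]{Hartl}, see also \cite[Conjecture~11.4.4]{DOR}, asks for a \emph{unique largest} connected dense open subspace of $\cF^\wa$, stable under the $\sigma$-centralizer $J_b(\Qp)$ and containing all classical points, on which these local systems exist and form a tensor functor in $\rho$.

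For minuscule $\mu$, the candidate is the admissible locus $\cF^\adm\subset\cF^\wa$. It was constructed, together with a tensor functor $\bbV$ having the required fibers, by Hartl \cite{Hartl} and Faltings \cite{Faltings} for two consecutive Hodge--Tate weights, and in general by means of the Fargues--Fontaine curve \cite{FF,KL,SW}. Hartl made two conjectures about this space: that it is connected, and that it is the largest possible one. The first was proved by Gleason--Louren\c co \cite{GL}. The second holds trivially when $\cF^\adm=\cF^\wa$. For basic $[b]\in B(G,\mu)$, this equality characterizes the fully Hodge--Newton decomposable case \cite{CFS}, and Shram \cite{Shram} and Mieda \cite{Mieda} have recently shown that it is equivalent to cocompactness of $\cF^\adm$ under $J_b(\Qp)$. We know of no case with $\cF^\adm\ne\cF^\wa$ in which maximality had been proved. Even the existence of a largest subspace was open, because local systems with the same classical fibers need not glue \cite[Remark~2.4(d)]{Hartl}.

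We prove maximality for all $G$ and all $b$. A single faithful representation suffices, and no tensor structure or equivariance is needed.

\begin{introtheorem}[Theorem~\ref{thm:maximality}]\label{thm:A}
Let $\rho$ be a faithful representation of $G$.
\begin{enumerate}
\item Let $U\subset\cF^\an$ be a nonempty open subspace. There is a $\Qp$-local system on $U$ with fiber $V_{\rho,s}$ at every classical point $s\in U\cap\cF^\wa$ if and only if $\mu$ is minuscule and $U\subset\cF^\adm$.
\item Let $\mu$ be minuscule, and let $f:S\to\cF^\wa$ be a morphism from an arbitrary rigid space over $\breve E$. There is a $\Qp$-local system on $S$ with fiber $V_{\rho,f(s)}$ at every classical point $s$ if and only if $f$ factors through $\cF^\adm$.
\end{enumerate}
\end{introtheorem}

This supplies the remaining clause of the refined Rapoport--Zink conjecture for minuscule $\mu$, and it characterizes $\cF^\adm$ purely in terms of Fontaine's functor at classical points. Since $U$ need not lie in $\cF^\wa$, it also shows that $\bbV(\rho)$ extends across no boundary point of $\cF^\adm$. The failure of the conjecture for non-minuscule $\mu$ is not new: it is recorded in \cite[\S5]{RV} as an observation of Fargues and Scholze. The new assertion in (i) is the inclusion $U\subset\cF^\adm$.

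Theorem~\ref{thm:A} is a special case of a result in which no group appears. Let $S$ be a smooth rigid space over a finite extension of $\Qb$. A \emph{family of filtered isocrystals} $\cD$ on $S$ is an isocrystal $(D,\varphi)$ with a filtration of $D\otimes\cO_S$ by subbundles. If $\cD$ satisfies Griffiths transversality, each geometric point $x$ of $S$ gives a vector bundle $\cV_x$ on the Fargues--Fontaine curve. We call $\cD$ \emph{admissible at $x$} if $\cV_x$ is trivial.

\begin{introtheorem}[Theorem~\ref{thm:interpolation}]\label{thm:B}
The following conditions are equivalent:
\begin{enumerate}
\item there is a $\Qp$-local system $\bbL$ on $S$ such that $\bbL_s$ is crystalline and $D_\cris(\bbL_s)\cong\cD_s$ for all classical points $s$ of some dense open subset of $S$;
\item $\cD$ satisfies Griffiths transversality and is admissible at every point of $S$.
\end{enumerate}
\end{introtheorem}

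No compatibility is imposed between the isomorphisms in (i) at different points. The closest earlier results are the pointwise theorems of Liu--Zhu \cite{LZ}, Shimizu \cite{Shimizu} and Guo--Yang \cite{GY}, which deduce from the classical fibers of a local system that it is de Rham, semistable or crystalline. We use the first two to compare $\bbL$ with $\cD$ near each classical point. The difficulty is that the resulting neighborhoods need not cover $S$. For example, $\cF^\adm$ is itself a neighborhood of all classical points of $\cF^\wa$.

We reach the other points by a limit argument. Let $L$ be the fiber of $\bbL$, of dimension $n$. At classical points we have isomorphisms $\alpha_s:L\otimes\cO\to\cV_s$. Projectivized Banach--Colmez spaces are proper \cite{FS}, so at any point $x$ the tuples $(\wedge^k\alpha_s)_{1\le k\le n}$ accumulate, after rescaling, at a tuple of nonzero maps $\beta_k:\wedge^kL\otimes\cO\to\wedge^k\cV_x$. This is the classical device of complete collineations; see \cite{Thaddeus}. By itself it proves nothing, since an unstable bundle of degree zero has many sections. However, the $\alpha_s$ can be chosen to satisfy a differential condition at the point $\infty$ of the curve, which we call \emph{horizontality}. This condition passes to the limit, and it has the following consequence.

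\begin{introproposition}[Proposition~\ref{prop:nondegeneracy}]\label{prop:C}
Let $\bbL$ be a de Rham local system, and let $\cD$ be a transversal family which is weakly admissible at all classical points. If $\beta:L\otimes\cO\to\cV_x$ is horizontal, then for each $v\in L$ the section $\beta(v)$ is either zero or nowhere vanishing.
\end{introproposition}

The proof is modeled on the theorem of the fixed part in complex Hodge theory. A suitable exterior product of sections $\beta(v)$ turns out to involve only the part of the filtration that is constant on $S$, so it can be studied at a single classical point. Applying Proposition~\ref{prop:C} to all the $\beta_k$ produces a full flag in $\cV_x$ with trivial graded pieces, which proves Theorem~\ref{thm:B}.

The same method addresses the gluing problem mentioned above. Let $\overline G$ be the product of those $\Qp$-simple factors of $G^\ad$ on which $\mu$ is nontrivial.

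\begin{introtheorem}[Theorem~\ref{thm:uniqueness}]\label{thm:D}
Let $\mu$ be minuscule, let $U\subset\cF^\adm$ be open, and let $\bbL$ be a tensor functor from $\Rep_{\Qp}(G)$ to local systems on $U$. Suppose that $\bbL_s\cong\bbV_s$, as tensor functors to Galois representations, at every classical point $s\in U$. Then the restrictions of $\bbL$ and $\bbV$ to $\Rep_{\Qp}(\overline G)$ are uniquely isomorphic.
\end{introtheorem}

Section~\ref{sec:classical} compares $\bbL$ and $\cD$ near classical points. Section~\ref{sec:horizontal} introduces horizontal morphisms and proves Proposition~\ref{prop:C}. The limit argument is carried out in Section~\ref{sec:limit}, and Section~\ref{sec:period} contains the applications to period domains.

\section{Interpolation near classical points}\label{sec:classical}

\subsection{Families of filtered isocrystals}

In Sections~\ref{sec:classical}--\ref{sec:limit}, $K$ is a finite extension of $\Qb$ and $S$ is a smooth rigid space over $K$, viewed as an adic space. Its classical points, those with residue field finite over $K$, are dense. A \emph{local system} is an \'etale $\Qp$-local system. It contains a $\mathbb Z_p$-lattice locally on $S$, and it may equally be viewed on the pro-\'etale site \cite[\S\S8.4 and 9.1]{KL}. A \emph{filtered connection} is a vector bundle with an integrable connection $\nabla$ and a finite decreasing filtration by subbundles such that $\nabla\Fil^m\subset\Fil^{m-1}\otimes\Omega^1_S$.

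\begin{definition}\label{def:family}
A \emph{family of filtered isocrystals} $\cD$ on $S$ consists of an isocrystal $(D,\varphi)$ over $\Qb$ and a finite decreasing filtration of $D\otimes_{\Qb}\cO_S$ by subbundles. It is \emph{transversal} if $1\otimes d$ makes $D\otimes\cO_S$ a filtered connection, which we then also denote by $\cD$. A local system $\bbL$ on $S$ \emph{interpolates} $\cD$ on an open subset $S^\circ\subset S$ if, for every classical point $s\in S^\circ$, the representation $\bbL_s$ is crystalline and $D_\cris(\bbL_s)\cong\cD_s$ as filtered isocrystals.
\end{definition}

Fontaine's functors are covariant throughout, and $t_H$, $t_N$ denote the usual Hodge and Newton numbers. We rely on the following two results.

\begin{theorem}[Liu--Zhu, Shimizu]\label{thm:input}
Let $\bbL$ be a local system on $S$ which is de Rham at some classical point of each connected component.
\begin{enumerate}
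\item $\bbL$ is de Rham. That is, there are a filtered connection $D_\dR(\bbL)$ and an isomorphism $\bbL\otimes\cO\bbB_\dR\cong D_\dR(\bbL)\otimes\cO\bbB_\dR$ respecting filtrations and connections. Their formation commutes with pullback and tensor operations.
\item Every classical point lies in the image of an \'etale map $S'=\Spa K'\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle\to S$, with $K'/K$ finite, over which $\bbL$ is horizontal semistable. In particular, $\bbL$ is semistable at all classical points of $S'$, and there are a $(\varphi,N)$-module $D'$ over $\Qb$ and an isomorphism of connections $D'\otimes\cO_{S'}\cong D_\dR(\bbL)|_{S'}$ whose fiber at each classical $s\in S'$ comes from an isomorphism $D'\cong D_{\mathrm{st}}(\bbL_s)$.
\end{enumerate}
\end{theorem}

Assertion (i) is the rigidity theorem of \cite{LZ}; see \cite{Shimizu} for its statement over our base field. Assertion (ii) is the main result of \cite{Shimizu}; see Theorem~1.9 and the proof of Theorem~1.1 there.

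\subsection{Spreading out an isomorphism}

The next lemma uses local compactness of $\Qp$ and the ultrametric inequality in the same way as the attainment argument in \cite[Theorem~1.6]{Shram}.

\begin{lemma}\label{lem:generic}
Let $W\subset K\langle T_1,\dots,T_d\rangle^{\oplus r}$ be a finite-dimensional $\Qp$-subspace. There is a point $a\in\cO_K^d$ such that evaluation at $a$ is injective on $W$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ be the Gauss norm. The set $\Sigma=\{w\in W:|p|\le\|w\|\le1\}$ is compact, so it is covered by finitely many balls $\{w:\|w-w_j\|<\|w_j\|\}$. The residue field of $K$ is infinite, so we can choose $a$ with $\|w_j(a)\|=\|w_j\|$ for all $j$. Then $\|w(a)\|=\|w_j\|\ne0$ on the $j$-th ball. Every nonzero element of $W$ has a $\Qp$-multiple in $\Sigma$.
\end{proof}

\begin{proposition}\label{prop:spreading}
Suppose that $\bbL$ interpolates $\cD$ on a dense open subset $S^\circ\subset S$. Then $\bbL$ is de Rham, $\cD$ is transversal, and $\cD$ is weakly admissible at every classical point of $S$. Moreover, every classical point lies in the image of an \'etale map $S'\to S$, with $S'$ connected, such that:
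\begin{enumerate}
\item $\bbL$ is crystalline at all classical points of $S'$;
\item for some classical point $a\in S'$ above $S^\circ$, every isomorphism $D_\cris(\bbL_a)\cong\cD_a$ extends to an isomorphism of filtered connections
\[
h:D_\dR(\bbL)|_{S'}\overset\sim\longrightarrow\cD|_{S'}
\]
whose fiber at each classical $s\in S'$ comes from an isomorphism $D_\cris(\bbL_s)\cong\cD_s$.
\end{enumerate}
\end{proposition}
\begin{proof}
Theorem~\ref{thm:input} applies to $\bbL$. Take $S'$, $K'$ and $D'$ as in its second part, and filter $D'\otimes\cO_{S'}$ through its identification with $D_\dR(\bbL)$. The space $H=\Hom_\varphi(D',D)$ is finite-dimensional over $\Qp$. Consider the vector bundle $\mathcal Q=\cHom(D'\otimes\cO_{S'},D\otimes\cO_{S'})/\Fil^0$ and the natural $\Qp$-linear map $\omega:H\to\Gamma(S',\mathcal Q)$.

The preimage of $S^\circ$ in $S'$ is nonempty. After enlarging $K'$, it contains a closed polydisc $P$, open in $S'$, on which $\mathcal Q$ is free. Since $S'$ is smooth and connected, restriction to $P$ is injective on $\Gamma(S',\mathcal Q)$. Lemma~\ref{lem:generic} therefore gives a classical point $a\in P$ such that
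\begin{equation}\label{eq:generic}
\omega(h)(a)=0\quad\Longrightarrow\quad\omega(h)=0\qquad(h\in H).
\end{equation}

As $\bbL_a$ is crystalline, $N=0$ on $D'$, which gives (i). An isomorphism $D_\cris(\bbL_a)\cong\cD_a$ is an invertible $h\in H$ that matches the filtrations at $a$. By \eqref{eq:generic}, $h\otimes1$ maps each $\Fil^m$ into $\Fil^m$ over all of $S'$. These subbundles have equal ranks, so $h\otimes1$ identifies them. This gives (ii).

By hypothesis at least one such $h$ exists. Hence $\cD|_{S'}$ is transversal, and it is weakly admissible at classical points. Both properties follow for $\cD$: transversality is the vanishing of an $\cO_S$-linear map of vector bundles, and weak admissibility is insensitive to field extensions.
\end{proof}

\section{Horizontal morphisms on the Fargues--Fontaine curve}\label{sec:horizontal}

In this section we attach bundles on the Fargues--Fontaine curve to a transversal family, and we study their sections at an arbitrary point of $S$.

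\subsection{Lattices and modifications}

\begin{convention}\label{conv:chart}
We say that $S$ is a \emph{chart} if $S=\Spa A$ is a connected affinoid with a $K$-rational point and with coordinates $T_1,\dots,T_d\in A^\times$ defining a map to the torus which is a composite of rational embeddings and finite \'etale maps. A chart is geometrically connected. Every smooth rigid space has an \'etale cover by charts over finite extensions of $K$.

For a chart, let $\tS=\Spa(R,R^+)$ be the universal pro-finite-\'etale cover. It is a connected affinoid perfectoid space over $\Cp$, and $\tS\to S$ is open and surjective. Hence the points of $\tS$ above classical points are dense. Local systems on a chart are assumed to contain a lattice. Such a local system $\bbL$ is constant on $\tS$, and we denote its fiber by $L$.
\end{convention}

Let $S$ be a chart, and let $\xi$ be a uniformizer of $\BdR^+(\Cp)$. Let $B^+$ denote either $\bbB_\dR^+(R)$, or $\BdR^+(C)$ for a geometric point $x:\Spa(C,C^+)\to\tS$. Put $\tB=B^+[[u_1,\dots,u_d]]$. By \cite[Proposition~6.10]{Scholze}, $\cO\bbB^+_\dR$ is on $\tS$ the power series ring over $\bbB_\dR^+$ in $u_i=T_i-[T_i^\flat]$. We thus have a $K$-algebra map $\tau:A\to\tB$ intertwining $\partial/\partial T_i$ and $\partial/\partial u_i$. Let $\tau_0:A\to B^+$ be its value at $u=0$.

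For a filtered connection $\cN$, put $M(\cN)=(\cN\otimes_A\tB)^{\nabla=0}$. By Taylor's formula, $M(\cN)\otimes_{B^+}\tB=\cN\otimes_A\tB$, and setting $u=0$ identifies $M(\cN)$ with $\cN\otimes_{A,\tau_0}B^+$. Define
\begin{equation}\label{eq:lattices}
\begin{aligned}
\tL(\cN)&=\sum_m\xi^{-m}\Fil^m\cN\otimes_{A,\tau}\tB\ \subset\ M(\cN)\otimes_{B^+}\tB[1/\xi],\\
\Lambda(\cN)&=\sum_m\xi^{-m}\Fil^m\cN\otimes_{A,\tau_0}B^+\ \subset\ M(\cN)[1/\xi].
\end{aligned}
\end{equation}
Splitting the filtration over $A$ shows that these modules are finite projective, that they commute with exterior powers, and that setting $u=0$ maps $\tL(\cN)$ onto $\Lambda(\cN)$.

The horizontal extension of $e\in\Fil^m\cN$ is $\sum_I(-u)^I\nabla^Ie/I!$. By transversality it lies in $\Fil^m(\cN\otimes\cO\bbB_\dR^+)$. Conversely, setting $u=0$ respects filtrations. So $M(\cN)$ and $\Lambda(\cN)$ are the values of the $\bbB^+_\dR$-local systems
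\[
(\cN\otimes\cO\bbB_\dR^+)^{\nabla=0}\qquad\text{and}\qquad\Fil^0(\cN\otimes\cO\bbB_\dR)^{\nabla=0}
\]
of \cite[\S7]{Scholze}. In particular they are independent of the coordinates and commute with pullback. If $x$ lies above a classical point $s$, this gives
\begin{equation}\label{eq:classical}
M(\cN)=\cN_s\otimes_{k(s)}\BdR^+(C),\qquad\Lambda(\cN)=\Fil^0\bigl(\cN_s\otimes_{k(s)}\BdR(C)\bigr).
\end{equation}
For a de Rham local system $\bbL$, the comparison isomorphism gives
\begin{equation}\label{eq:comparison}
L\otimes_{\Qp}B^+=\Lambda(D_\dR(\bbL)).
\end{equation}

Now let $\cD$ be a transversal family, so that $M(\cD)=D\otimes_{\Qb}B^+$. The isocrystal $D$ defines a vector bundle $\cE(D)$ of degree $-t_N(D)$ on the relative Fargues--Fontaine curve of $\tS$. Its completion along the divisor $\infty$ is $D\otimes\bbB_\dR^+(R)$. Let $\cV=\cV(\cD)$ be the modification of $\cE(D)$ at $\infty$ given by the lattice $\Lambda(\cD)$. We write $\cV_x$ for its fiber at a geometric point $x$, viewed as a vector bundle on the schematic curve $X=X_{C^\flat}$.

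\begin{definition}\label{def:admissible}
A transversal family is \emph{admissible} at a point of $S$ if, in some chart, $\cV_x$ is trivial for some geometric point $x$ above it.
\end{definition}

This does not depend on the chart or on $x$. At a classical point $s$, it is equivalent to weak admissibility of $\cD_s$, and then $\cV_x=V_\cris(\cD_s)\otimes\cO_X$. In view of \eqref{eq:classical}, this is the theorem of Colmez--Fontaine in the form given in \cite[Chapter~10]{FF}.

\subsection{The fixed part}

For the rest of this section, $S$ is a chart and $\cD$ is a transversal family which is weakly admissible at all classical points. We fix a geometric point $x$ of $\tS$, and write $B^+=\BdR^+(C)$ and $\BdR=\BdR(C)$. Put
\[
F^m=\{e\in D_K:e\otimes1\in\Fil^m\cD\},\qquad\Lambda^\fix=\sum_m\xi^{-m}F^m\otimes_KB^+.
\]
Clearly $\Lambda^\fix$ is contained in both $\Lambda(\cD)$ and $\tL(\cD)$.

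\begin{lemma}\label{lem:constant}
Inside $D\otimes\tB[1/\xi]$, one has $(D\otimes\BdR)\cap\tL(\cD)=\Lambda^\fix$.
\end{lemma}
\begin{proof}
Modulo $\xi$, the map $\tau$ is the Taylor expansion $A\to C[[u]]$ at $x$. Since $S_C$ is smooth and connected, $A\otimes_KC\to C[[u]]$ is injective. The space $D_K/F^m$ embeds into the projective $A$-module $Q^m=(D\otimes A)/\Fil^m$. It follows that
\begin{equation}\label{eq:injection}
(D_K/F^m)\otimes_KC\longrightarrow Q^m\otimes_AC[[u]]
\end{equation}
is injective.

Let $w\in(D\otimes\xi^{-m}B^+)\cap\tL(\cD)$. We show $w\in\Lambda^\fix$ by induction on $m$. For $m\ll0$ we have $F^m=D_K$ and there is nothing to prove. In general, let $\overline w\in D_C$ be the reduction of $\xi^mw$. In a basis of $D\otimes\tB$ adapted to the filtration, the coordinates of $\xi^mw$ of weight less than $m$ are divisible by $\xi$. Thus $\overline w$ maps to zero in $Q^m\otimes_AC[[u]]$, and $\overline w\in F^m\otimes_KC$ by \eqref{eq:injection}. Subtracting an element of $\xi^{-m}F^m\otimes_KB^+$ from $w$ now lowers $m$.
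\end{proof}

\begin{proposition}\label{prop:fixed}
Let $w\in H^0(X,\cV_x)$ be a nonzero section whose completion at $\infty$ lies in $\Lambda^\fix$. Then $w$ vanishes nowhere on $X$.
\end{proposition}
\begin{proof}
Choose $s\in S(K)$, and let $V=V_\cris(\cD_s)\subset D\otimes\BdR(\Cp)$. The modification of $\cE(D)$ on $X$ given by $\Fil^0(\cD_s\otimes_K\BdR)$ is $V\otimes\cO_X$. This lattice contains $\Lambda^\fix$, and the modification agrees with $\cV_x$ away from $\infty$. Hence $w$ is also a global section of $V\otimes\cO_X$, so that
\[
w\in W:=V\cap\Lambda^\fix.
\]
The intersection of $\Lambda^\fix$ with $D\otimes\BdR(\Cp)$ is $\sum_m\xi^{-m}F^m\otimes_K\BdR^+(\Cp)$, which is stable under $\Gal(\overline K/K)$. Thus $W$ is a subrepresentation of $V$. It is therefore crystalline, and $D'=D_\cris(W)$ is a subisocrystal of $D$ with $W\otimes\cO_X=\cE(D')$ away from $\infty$.

Let $\cV'\subset\cV_x$ be the subbundle which equals $\cE(D')$ away from $\infty$. Its lattice at $\infty$ is $\Lambda'=\Lambda(\cD)\cap(D'\otimes\BdR)$. Since $W\subset\Lambda^\fix\subset\Lambda(\cD)$, we have an injection of bundles of equal rank
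\begin{equation}\label{eq:W}
W\otimes\cO_X\longrightarrow\cV'.
\end{equation}
By the theory of elementary divisors, $\deg\cV'+t_N(D')$ is the Hodge number of the filtration of $D'_C$ whose $m$-th step is the image of $\xi^m\Lambda'\cap(D'\otimes B^+)$. By \eqref{eq:lattices}, this step is contained in $D'_C\cap\Fil_x^m$. Consequently
\[
\deg\cV'\le t_H(D',\Fil_x)-t_N(D').
\]
The locus in $\Spec A$ where $t_H(D',\Fil)>t_N(D')$ is Zariski closed. By weak admissibility it has no closed point, so it is empty. Hence $\deg\cV'\le0$, and \eqref{eq:W} is an isomorphism. Thus $w$ is a nonzero section of a trivial subbundle of $\cV_x$.
\end{proof}

\subsection{Horizontal morphisms}

For a filtered connection $\cN$, put $\cN_0=\Fil^0\cN$, and let $\cN_{j+1}$ be the kernel of the $\cO_S$-linear map $\cN_j\to(\cN/\cN_j)\otimes\Omega_S^1$ induced by $\nabla$. By induction, each $\cN/\cN_j$ is torsion-free. Comparing ranks, the sequence becomes constant, with value $\cN^\hor$, say. This is the largest $\nabla$-stable subsheaf of $\Fil^0\cN$. It is a subbundle, because coherent modules with connection are locally free. Its formation commutes with direct sums and with \'etale pullback.

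Let $\bbL$ be a de Rham local system on $S$, and put
\[
\cN=D_\dR(\bbL),\qquad\cH=\cHom(\cN,\cD)^\hor.
\]
By \eqref{eq:comparison}, the completion at $\infty$ of a morphism $\beta:L\otimes\cO_X\to\cV_x$ is a map $\widehat\beta:\Lambda(\cN)\to\Lambda(\cD)$. We regard it as an element of $M(\cHom(\cN,\cD))[1/\xi]$.

\begin{definition}\label{def:horizontal}
The morphism $\beta$ is \emph{horizontal} if $\widehat\beta\in M(\cH)$.
\end{definition}

\begin{remark}\label{rem:horizontal}
Let $h$ be as in Proposition~\ref{prop:spreading}, and let $x$ lie above a classical point $s\in S'$. The fiber $h_s$ defines an isomorphism $\alpha:L\otimes\cO_X\to\cV_x$, with $\widehat\alpha=h_s\otimes1$ under \eqref{eq:classical}. As $h$ is a morphism of filtered connections, it is a section of $\cH$ over $S'$. So $\alpha$ is horizontal. The same argument applied to $\wedge^kh$ shows that $\wedge^k\alpha$ is horizontal for the pair $(\wedge^k\bbL,\wedge^k\cD)$.
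\end{remark}

\begin{proposition}\label{prop:nondegeneracy}
Let $\beta:L\otimes\cO_X\to\cV_x$ be horizontal. For every $v\in L$, the section $\beta(v)$ is either zero or nowhere vanishing.
\end{proposition}
\begin{proof}
Suppose that $\beta(v)\ne0$, and let $r$ be the generic rank of $\beta$. Choose $v_1=v,v_2,\dots,v_r\in L$ such that
\[
w=\beta(v_1)\wedge\dots\wedge\beta(v_r)\in H^0(X,\wedge^r\cV_x)
\]
is nonzero. It suffices to show that $w$ vanishes nowhere. The family $\wedge^r\cD$ is transversal, and it is weakly admissible at classical points because exterior powers of crystalline representations are crystalline. By Lemma~\ref{lem:constant} and Proposition~\ref{prop:fixed}, it is therefore enough to prove that the completion $\widehat w\in\wedge^rD\otimes\BdR$ lies in $\tL(\wedge^r\cD)$.

Over $\BdR$, the map $\wedge^r\widehat\beta$ has rank one. So it is $y\mapsto\ell(y)\widehat w$ for a linear form $\ell$ on $M(\wedge^r\cN)[1/\xi]$ with $\ell(v_1\wedge\dots\wedge v_r)=1$. Extend $\widehat\beta$ and $\ell$ linearly to $\tB[1/\xi]$. By horizontality,
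\[
\widehat\beta\in\cH\otimes_A\tB\subset\Fil^0\cHom(\cN,\cD)\otimes_A\tB.
\]
Hence $\widehat\beta$ maps $\tL(\cN)$ into $\tL(\cD)$, and $\wedge^r\widehat\beta$ maps $\tL(\wedge^r\cN)$ into $\tL(\wedge^r\cD)$.

Lift $v_1\wedge\dots\wedge v_r\in\Lambda(\wedge^r\cN)$ to an element $y\in\tL(\wedge^r\cN)$, and put $f=\ell(y)\in\tB[1/\xi]$. Then
\[
f\widehat w\in\tL(\wedge^r\cD),\qquad f|_{u=0}=1.
\]
Write $f=\xi^{-e}f'$ with $f'\in\tB\setminus\xi\tB$. Since $f'|_{u=0}=\xi^e$ lies in $B^+$, we have $e\ge0$, and so $f'\widehat w\in\tL(\wedge^r\cD)$. Now $\tL(\wedge^r\cD)$ is free over the local ring $\tB$, and it contains a multiple of $\widehat w$ by a power of $\xi$. Since $\xi$ is a prime element of $\tB$ not dividing $f'$, we conclude that $\widehat w\in\tL(\wedge^r\cD)$.
\end{proof}

\section{Admissibility of interpolated families}\label{sec:limit}

We now construct horizontal morphisms at every point by passing to the limit from classical points. For a vector bundle $\cW$ on the relative Fargues--Fontaine curve of $\tS$, let $\BC(\cW)\to\tS$ be the diamond of its global sections. By \cite[Proposition~II.2.16]{FS}, the quotient $(\BC(\cW)\setminus\{0\})/\underline{\Qp^\times}$ is proper over $\tS$. We also need the following standard fact; compare the proof of \cite[Lemma~19.1.4]{SW}.

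\begin{lemma}\label{lem:closed}
Let $T$ be an affinoid perfectoid space over $\Cp$, and let $f\in\bbB_\dR(T)$. The locus in $|T|$ where $f$ lies in $\BdR^+$ is closed, and so is the locus where $f=0$.
\end{lemma}
\begin{proof}
If $f\in\xi^j\bbB_\dR^+(T)$, the locus where $f\in\xi^{j+1}\BdR^+$ is the zero set of the function $\theta(\xi^{-j}f)$. It is closed and underlies an affinoid perfectoid space. Restricting to this space and repeating, we find that the locus where $f\in\xi^m\BdR^+$ is closed for each $m$. Take $m=0$, respectively the intersection over all $m$.
\end{proof}

Over $\tS$, the module $M(\cH)$ is a direct summand of the finite projective $\bbB_\dR^+(R)$-module $M(\cHom(\cN,\cD))$. The lemma therefore shows that horizontality is a closed condition in any family of morphisms $L\otimes\cO\to\cV$ parametrized by a perfectoid space over $\tS$.

\begin{theorem}\label{thm:interpolation}
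For a family of filtered isocrystals $\cD$ on a smooth rigid space $S$, the following are equivalent:
\begin{enumerate}
\item some local system on $S$ interpolates $\cD$ on a dense open subset;
\item $\cD$ is transversal and admissible at every point of $S$;
\item some local system interpolates $\cD$ on all of $S$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (ii). Fiberwise trivial bundles on the relative curve are equivalent to pro-\'etale local systems, by Kedlaya--Liu \cite{KL}; see \cite[Corollary~II.2.20]{FS}. The lattice defining $\cV$ is a sheaf on the pro-\'etale site of $S$, so $\cV=\bbV\otimes\cO$ for a local system $\bbV$ on $S$. Its classical fibers are the $V_\cris(\cD_s)$. This gives (iii), which trivially implies (i).

Assume (i), with local system $\bbL$ of rank $n$. By Proposition~\ref{prop:spreading}, $\bbL$ is de Rham, and $\cD$ is transversal and weakly admissible at all classical points. To prove admissibility we may assume that $S$ is a chart. Consider the fiber product over $\tS$
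\[
Y=\prod_{k=1}^n\Bigl(\BC\bigl(\wedge^kL^\vee\otimes\wedge^k\cV\bigr)\setminus\{0\}\Bigr).
\]
A geometric point of $Y$ above $x$ is a tuple of nonzero morphisms $\beta_k:\wedge^kL\otimes\cO_X\to\wedge^k\cV_x$. Let $Z\subset|Y|$ be the locus where the following two conditions hold:
\begin{enumerate}[label=\textup{(\alph*)}]
\item each $\beta_k$ is horizontal for the pair $(\wedge^k\bbL,\wedge^k\cD)$;
\item for every basis $v_1,\dots,v_n$ of $L$, the vectors $\widehat\beta_k(v_1\wedge\dots\wedge v_k)\in\wedge^kD\otimes\BdR$ satisfy the multihomogeneous equations of the variety of full flags of $D$ in $\prod_k\bbP(\wedge^kD)$.
\end{enumerate}
By Lemma~\ref{lem:closed}, $Z$ is closed. Both conditions are invariant under scaling each $\beta_k$ by $\Qp^\times$, so $Z$ is the preimage of a closed subset of $Y/(\underline{\Qp^\times})^n$. This quotient is proper over $\tS$. Therefore the image of $Z$ in $|\tS|$ is closed.

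This image contains every point above a classical point. Indeed, for $\alpha$ as in Remark~\ref{rem:horizontal}, the tuple $(\wedge^k\alpha)_k$ satisfies (a), and it satisfies (b) because $\alpha$ is an isomorphism. These points are dense, so $Z\to|\tS|$ is surjective.

Thus every point of $S$ lifts to a geometric point $x$ of $\tS$ carrying a tuple $(\beta_k)$ in $Z$. Decomposable vectors span $\wedge^kL$, so for each $k$ the condition $\beta_k(v_1\wedge\dots\wedge v_k)\ne0$ defines a nonempty Zariski open set of bases of $L$. Choose a basis in all of these sets, and put
\[
w_k=\beta_k(v_1\wedge\dots\wedge v_k)\in H^0(X,\wedge^k\cV_x).
\]
By (a) and Proposition~\ref{prop:nondegeneracy}, applied to $(\wedge^k\bbL,\wedge^k\cD)$, each $w_k$ vanishes nowhere. So the $w_k$ define a section of the product of the bundles of lines $\bbP(\wedge^k\cV_x)$ over $X$. The function field of $X$ embeds into $\BdR$, so by (b) this section lies generically in the closed subscheme of full flags of $\cV_x$. As $X$ is integral, it lies in that subscheme everywhere.

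We obtain subbundles $0=\cW_0\subset\cW_1\subset\dots\subset\cW_n=\cV_x$ such that $w_k$ trivializes $\det\cW_k$. Hence $\cW_k/\cW_{k-1}\cong\cO_X$ for all $k$. Since $H^1(X,\cO_X)=0$ \cite{FF}, the bundle $\cV_x$ is trivial.
\end{proof}

\section{Maximality of admissible period domains}\label{sec:period}

We now apply Theorem~\ref{thm:interpolation} to the tautological family on a flag variety.

\subsection{The tautological family}

Keep the notation of the introduction. We identify an open subspace of $\cF^\an$ with the corresponding open subspace of the adic analytification of $\cF$. A local system on the former in the sense of de Jong \cite{dJ} gives a local system on the latter with the same classical fibers.

A representation $\rho:G\to\GL(W)$ defines a family $\cD_\rho$ on $\cF$, with isocrystal $(W\otimes\Qb,\rho(b)\sigma)$. At the point $gP_\mu$, the subspace $\Fil^m$ is the translate by $\rho(g)$ of the sum of the $\mu$-weight spaces of weight at least $m$.

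Suppose that $\mu$ is minuscule. For $x\in\cF(C)$, choose $g\in G(\BdR^+(C))$ whose reduction represents $x$. The coset $g\mu(\xi)^{-1}G(\BdR^+(C))$ depends only on $x$, and it defines a modification $\cE_{b,x}$ of the $G$-bundle $\cE_b$. By definition, $x\in\cF^\adm$ if $\rho_*\cE_{b,x}$ is trivial for one faithful $\rho$, or equivalently for all $\rho$; see \cite[\S4.1]{Shram}, whose conventions we follow.

\begin{lemma}\label{lem:tautological}
Let $\rho$ be faithful.
\begin{enumerate}
\item The restriction of $\cD_\rho$ to a nonempty open subspace is transversal if and only if $\mu$ is minuscule.
\item Let $\mu$ be minuscule, and let $f:S\to\cF$ be a morphism with $S$ smooth. Then $f^*\cD_\rho$ is admissible at $x$ if and only if $f(x)\in\cF^\adm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fg$ be the Lie algebra of $G$. The tangent space of $\cF$ at a geometric point $y$ is $\fg/\Fil_y^0\fg$, and a tangent vector differentiates the filtration through $d\rho$. Transversality at $y$ therefore means that $d\rho(\fg)\subset\Fil_y^{-1}\End(W)$. As $d\rho$ is injective, this says that all weights of $\mu$ on $\fg$ are at least $-1$. This proves (i).

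For (ii), work in a chart. Composing $f$ with $\tau_0$ gives a point of $\cF(B^+)$ lifting $f(x)$. Since $G\to G/P_\mu$ is smooth, this point is $gP_\mu$ for some $g\in G(B^+)$. By \eqref{eq:lattices},
\[
\Lambda(f^*\cD_\rho)=\rho\bigl(g\mu(\xi)^{-1}\bigr)(W\otimes B^+).
\]
Hence $\cV_x=\rho_*\cE_{b,f(x)}$.
\end{proof}

In particular, the universal local system $\bbV(\rho)$ on $\cF^\adm$ is the one attached to $\cD_\rho$ in the proof of Theorem~\ref{thm:interpolation}, and $D_\dR(\bbV(\rho))=\cD_\rho$ by \cite[Theorem~7.6]{Scholze}.

\subsection{The domain of the universal local system}

\begin{theorem}\label{thm:maximality}
Assume that $\cF^\wa\ne\varnothing$, and let $\rho$ be faithful.
\begin{enumerate}
\item A nonempty open subspace $U\subset\cF^\an$ carries a local system interpolating $\cD_\rho$ on $U\cap\cF^\wa$ if and only if $\mu$ is minuscule and $U\subset\cF^\adm$.
\item Let $\mu$ be minuscule, let $S$ be any rigid space over $\breve E$, and let $f:S\to\cF^\wa$ be a morphism. Some local system on $S$ has fiber $V_{\rho,f(s)}$ at every classical point $s$ if and only if $f$ factors through $\cF^\adm$.
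\end{enumerate}
\end{theorem}
\begin{proof}
In both parts, sufficiency follows by pulling back $\bbV(\rho)$.

For necessity in (i), note that the points of the scheme $\cF$ which are not weakly admissible form a union of Zariski closed subsets. As $\cF^\wa\ne\varnothing$, the generic point is weakly admissible. Every nonempty open subset of the adic space $U$ contains a point supported at the generic point, for example the image of the Gauss point of a small polydisc. Hence $U\cap\cF^\wa$ is dense in $U$. By Theorem~\ref{thm:interpolation}, $\cD_\rho|_U$ is transversal and everywhere admissible. Now apply Lemma~\ref{lem:tautological}.

For necessity in (ii), we may assume that $S$ is affinoid. Let $x\in S$, and let $S_1$ be the smooth locus of the reduced closed subspace defined by the support of $x$. Then $x\in S_1$, and the restriction of the local system interpolates $f^*\cD_\rho$ on $S_1$. Theorem~\ref{thm:interpolation} and Lemma~\ref{lem:tautological}(ii) give $f(x)\in\cF^\adm$.
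\end{proof}

Part (ii) covers the original formulation in \cite[p.~29]{RZ}: every \'etale space over $\cF^\wa$ with the property required there maps into $\cF^\adm$. Combining part (i) with \cite[Theorem~4.6]{Shram} gives a Galois-theoretic meaning to cocompactness.

\begin{corollary}
Let $\mu$ be minuscule and $\rho$ faithful. The $V_{\rho,s}$ are the fibers of a local system on all of $\cF^\wa$ if and only if $\cF^\adm$ is the union of the $J_b(\Qp)$-translates of a compact subset.
\end{corollary}
\begin{proof}
Both conditions are equivalent to $\cF^\adm=\cF^\wa$.
\end{proof}

\subsection{Uniqueness of the universal local system}

\begin{theorem}\label{thm:uniqueness}
Let $\mu$ be minuscule, let $U\subset\cF^\adm$ be open, and let $\bbL$ be a tensor functor from $\Rep_{\Qp}(G)$ to local systems on $U$. Suppose that the tensor functors $\bbL_s$ and $\bbV_s$ to Galois representations are isomorphic for every classical $s\in U$. Then there is a unique tensor isomorphism between the restrictions of $\bbL$ and $\bbV$ to $\Rep_{\Qp}(\overline G)$.
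\end{theorem}
\begin{proof}
A tensor isomorphism for a product of groups is the same as one for each factor. So fix a $\Qp$-simple factor $G_1$ of $\overline G$. Its Lie algebra $\fg_1$ is absolutely simple over a finite extension $F/\Qp$. Every representation of $G_1$ is a direct summand of a sum of tensor powers of $\fg_1$.

Because the assertion includes uniqueness, it is \'etale local. We may thus replace $U$ by a chart $S$, \'etale over $U$, on which $\bbL(\fg_1)$ and $\bbV(\fg_1)$ contain lattices. We may also assume that its base field $K$ contains all conjugates of $F$. The fibers $L$ and $V$ of these two local systems are Lie algebras over $F$, with actions of the Galois group $\Gamma$ of $\tS/S$. Put $H=\Hom_F(L,V)$. For $x\in\tS$, let $H_x\subset H$ be the $F$-subspace of maps which are horizontal at $x$.

Apply Proposition~\ref{prop:spreading} to $\bbL(\fg_1)$ and $\cD=\cD_{\fg_1}$, and let $h$ extend the isomorphism at $a$ induced by a tensor isomorphism $\bbL_a\cong\bbV_a$. The commutator of $h$ with an element of $F$ is killed by $\nabla$ and vanishes at $a$, so $h$ is $F$-linear. By Remark~\ref{rem:horizontal}, $H_x\ne0$ for every $x$ above a classical point.

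We claim that $\dim_FH_x\le1$ for all $x$. Choose an embedding $\iota:F\to K$ such that $\mu$ acts nontrivially on $\fg_\iota=\fg_1\otimes_{F,\iota}K$. Let $\cN_\iota$ and $\cD_\iota$ be the $\iota$-components of $D_\dR(\bbL(\fg_1))$ and $\cD$, and put $\cH_\iota=\cHom(\cN_\iota,\cD_\iota)^\hor$. Over $S'$, the map $h$ identifies $\cH_\iota$ with $\cHom(\cD_\iota,\cD_\iota)^\hor$. A $\nabla$-stable subbundle of a trivial connection is constant, since its classifying map to the Grassmannian has zero derivative. The image of $S'$ is Zariski dense in $\cF$, so this subbundle has geometric fiber
\[
N=\bigcap_{y\in\cF(\overline K)}\Fil_y^0\End(\fg_\iota\otimes_K\overline K).
\]
The space $N$ is a representation of the simple group with Lie algebra $\fg_\iota\otimes\overline K$, and the weights of $\mu$ on $N$ are nonnegative. They sum to zero, because a simple group has no nontrivial characters. So $\mu$, and hence the whole simple group, acts trivially on $N$. By Schur's lemma, $\cH_\iota$ has rank one. Therefore the image of $H_x$ in $H\otimes_{F,\iota}\BdR$ lies on a line, which proves the claim.

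By Lemma~\ref{lem:closed}, applied to the products of $\tS$ with compact open subsets of $H\setminus\{0\}$, the set
\[
\{(x,[\alpha]):0\ne\alpha\in H_x\}\subset|\tS|\times\bbP_F(H)
\]
is closed. As $\bbP_F(H)$ is compact, the projection of this set to $|\tS|$ is a closed map. It is injective by the claim and has dense image, so it is a homeomorphism. Thus $x\mapsto H_x$ is a continuous map from the connected space $|\tS|$ to the totally disconnected space $\bbP_F(H)$. It is therefore constant.

Horizontality does not depend on the coordinates, so $\Gamma$ permutes the $H_x$ and preserves their common value. Taking $x$ above $a$, we see that this line contains the $\fg_1$-component $\alpha$ of a tensor isomorphism of fiber functors. No other nonzero multiple of $\alpha$ preserves the Lie bracket. Hence $\alpha$ is $\Gamma$-invariant. Since $\fg_1$ generates $\Rep_{\Qp}(G_1)$, the tensor isomorphism is $\Gamma$-equivariant on this category, and so it descends to $S$.

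Finally, any tensor isomorphism over $S$ induces a morphism of filtered connections on $D_\dR$. Its $\fg_1$-component is thus horizontal and preserves the bracket, so it equals $\alpha$.
\end{proof}

\begin{remark}
Let $Z_G$ be the center of $G$. Twisting $\bbV|_U$ by a $Z_G(\Qp)$-torsor which is locally trivial in the Berkovich topology does not change its classical fibers. This is why Theorem~\ref{thm:uniqueness} is stated for $\overline G$, whereas Theorem~\ref{thm:maximality} needs no restriction on the group.
\end{remark}

\end{document}
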